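# Polylogarithmic Hardness of Machine Minimization and the Limits of Resource Augmentation for Unsplittable Flow on a Path

Claude

*Autonomous unpublished manuscript*

**Abstract.** In machine minimization, every job comes with a list of time intervals and must run during one of them. The goal is to use as few machines as possible. Equivalently, we ask for the least resource augmentation that lets us serve every bag in Unsplittable Flow on a Path with bags (bagUFP), when all demands and capacities are 1. Randomized rounding gives an $O(\log n/\log\log n)$-approximation, while the known hardness is $\Omega(\log\log n)$ [Chuzhoy, Naor, STOC 2004].

We improve the lower bound exponentially: there is no $(\log n)^{1/2-\varepsilon}$-approximation unless $\mathsf{NP}$ has quasi-polynomial-time algorithms. The same reduction shows that bagUFP has no PTAS under any constant resource augmentation, unless $\mathsf{P}=\mathsf{NP}$. More precisely, a $(1+\varepsilon)$-approximation needs the capacities to grow by a factor $(\log(1/\varepsilon))^{1/2-o(1)}$. With copies of the path in place of machines, both bounds extend to Unsplittable Flow on a Path with time windows, even if every window is the entire path.

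## 1 Introduction

An instance of Unsplittable Flow on a Path (UFP) consists of a path $G=(V,E)$ with edge capacities $u(e)$ and a set of tasks. Task $i$ has a weight $w(i)$ and asks for $d(i)$ units of capacity along a given subpath. One seeks a heaviest set of tasks that respects all capacities. If we read the edges as time slots, this is a scheduling problem with fixed start times, and it admits a PTAS [14].

Two extensions let the scheduler decide when a task runs. In **twUFP**, task $i$ may use any $p(i)$ consecutive edges of its time window. The case in which every window equals $E$ is called **spanUFP**. In the more general **bagUFP**, the tasks are grouped into bags, and at most one task may be taken from each bag.

Armbruster, Grandoni, Husić, Tinguely and Wiese [2] proved that spanUFP is already $\mathsf{APX}$-hard. They also showed that extra resources help. With capacities enlarged by a factor $1+O(\varepsilon)$, they obtain in quasi-polynomial time a $(2+\varepsilon)$-approximation for twUFP and a $(1+\varepsilon)$-approximation for spanUFP. This suggests a general question: how much extra resource does an efficient algorithm need to recover the whole optimum,  or all but an $\varepsilon$-fraction of it?

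For bagUFP with unit demands and capacities, this is a classical problem. Call each bag a *job* and its subpaths the *options* of the job. A *schedule* chooses at most one option per job, and it is *complete* if it chooses one for every job. Its *load* is the largest number of chosen options that share an edge. The load is both the capacity and the number of machines that the schedule needs. *Machine minimization*, in its discrete version, asks for a complete schedule of minimum load.

Let $n$ be the size of the input. The randomized rounding of Raghavan and Thompson [18] gives an $O(\log n/\log\log n)$-approximation. Chuzhoy and Naor [10] proved a hardness of $\Omega(\log\log n)$, assuming $\mathsf{NP}\not\subseteq\mathrm{DTIME}(n^{O(\log\log\log n)})$. To our knowledge, this exponential gap has not been narrowed since. In this paper we show that the best achievable ratio is $(\log n)^{\Theta(1)}$, under a standard complexity assumption.

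### 1.1 Our Results and Techniques

Our main result is the following lower bound. Its assumptions are stronger than that of [10].

**Theorem 1.** *For every $\varepsilon>0$, machine minimization has no polynomial-time $(\log n)^{1/2-\varepsilon}$-approximation unless $\mathsf{NP}\subseteq\mathrm{DTIME}(n^{\mathrm{poly}(\log n)})$. Under the Exponential Time Hypothesis (ETH), the lower bound is*
$$\Omega\!\left(\frac{\sqrt{\log n}}{(\log\log n)^{3/2}}\right).$$
*Both bounds hold even if one machine is promised to suffice and any two options are nested or disjoint.*

The reduction tolerates the omission of a small fraction of the jobs, suitably weighted. This yields a trade-off between resource augmentation and profit that only assumes $\mathsf{P}\ne\mathsf{NP}$.

**Theorem 2.** *For every integer $c\ge2$ there is $\varepsilon\ge2^{-O(c^2\log^2c)}$ for which it is $\mathsf{NP}$-hard to distinguish the following two cases, given jobs with weights:*

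- *there is a complete schedule of load $1$;*
- *every schedule of load at most $c$ has less than a $(1-\varepsilon)$-fraction of the total weight.*

Thus, unless $\mathsf{P}=\mathsf{NP}$, a polynomial-time $(1+\varepsilon)$-approximation for bagUFP must enlarge the capacities by a factor
$$\Omega\!\left(\frac{\sqrt{\log(1/\varepsilon)}}{\log\log(1/\varepsilon)}\right).$$
For the instances of Theorem 2, a factor $O(\log(1/\varepsilon))$ suffices: fill one machine after another with the $2$-approximation of [5, 6].

Finally, we replace lists by time windows. A solution to twUFP *in $c$ rounds* consists of $c$ feasible solutions on disjoint sets of tasks. In other words, we are given $c$ copies of the path.

**Theorem 3.** *The lower bounds of Theorem 1 also hold for scheduling all tasks of a spanUFP instance in the fewest rounds. Theorem 2 also holds for spanUFP, with the number of rounds in place of the load. In both cases all input numbers are polynomially bounded.*

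So the augmentation used in [2] cannot be replaced by extra copies of the path. Slightly larger capacities give a QPTAS for spanUFP, whereas no constant number of copies does, unless $\mathsf{NP}$ has quasi-polynomial-time algorithms. The number of rounds can be approximated within $O(\log n)$, by repeatedly applying the constant-factor algorithm of [13] for unit weights.

We do not determine the exact exponent of $\log n$, which lies between $1/2$ and $1$. Our results concern schedules that contain nearly all of the weight, so they do not address the question in [2] about constant-factor approximations for twUFP.

We now explain the ideas behind the reduction. A high load is easy to force. Take a complete tree of nested intervals, and give each inner node a job whose options are the children of that node. Following the chosen options from the root leads to an edge whose load is the depth of the tree.

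For a hardness proof, however, load $1$ must be possible in the yes case. A job below an interval that may be occupied therefore needs alternatives elsewhere. In the no case, all these alternatives must be heavily loaded too. If each of them brings its own alternatives, the number of intervals that we must track is multiplied at every level. The instance then becomes doubly exponential in the depth, and the bound stops at $\log\log n$.

We keep the number of tracked intervals fixed. Each node of our recursion owns $2k$ disjoint intervals, called *columns*, and hosts a fresh copy of a Label Cover instance. Its jobs choose a column and some labels. A child of the node corresponds to a *test*, which names up to $k$ options that lie in distinct columns and contradict each other. The columns of the child are placed inside these options.

In the yes case, at most one option of each test is chosen. Every branch therefore loses at most one column per level, and free columns last for $k$ levels. In the no case, some test has $\Omega(k)$ chosen options. The *average* load of the columns then grows by a constant per level and reaches $\Omega(k)$. A test has a description of $k\cdot\mathrm{polylog}(k)\cdot\log s$ bits, where $s$ is the size of the initial formula. With $k$ levels, this gives $\log n\approx k^2$.

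Two obstacles remain.

1. A schedule might use only a few columns at each level. We therefore create jobs for every set of fewer than $k$ *forbidden* columns. Naming one such set for each option of a test would take about $k^2$ bits, which is too many. It suffices to use nested sets, each obtained from the previous one by forbidding its most popular column.
2. A schedule might send different parts of the Label Cover instance to different columns, so that no contradiction between columns is visible. We therefore let each job label a tuple of $O(\log k)$ vertices. Any set of tuples of density $\Omega(1/k)$ takes at least half of all possible values in an average coordinate.

### 1.2 Related work

Maximizing the weight of a schedule of load $1$ is the job interval selection problem. It is $\mathsf{APX}$-hard [21]. It has a $2$-approximation [5, 6], and an $(e/(e-1)+\varepsilon)$-approximation for unit weights [11]. For unit weights and time windows, recent work [3, 7] lowers the ratio to $12/11+\varepsilon$. General bagUFP has an $O(\log n/\log\log n)$-approximation [13].

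Chuzhoy, Guha, Khanna and Naor [8] gave an $O(\sqrt{\log n/\log\log n})$-approximation for the continuous version of machine minimization. There each job has one time window, and there are no demands or capacities. Our lower bounds do not apply to that version. For UFP with fixed subpaths, Kar, Khan and Wiese [17] approximate the number of rounds within $O(\log\log n)$. Theorem 3 shows that time windows make this problem much harder.

Chuzhoy and Naor [10] proved their bound also for congestion minimization in directed graphs. For that problem, the hardness was later raised to the tight $\Omega(\log n/\log\log n)$ [1, 9]. Nearly logarithmic hardness is also known for vector scheduling [20]. In both problems one choice can use many unrelated resources, which an interval cannot do.

Several of our ingredients come from earlier work. Encoding the answers of provers by nested layers of intervals goes back to [10]. Comparing many provers that disagree pairwise is an idea of Feige [12]. Composing Label Cover with itself along a tree follows Halperin and Krauthgamer [15]. In Section 3 we let demands decrease as lengths increase, a device also used in [2, 17].

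## 2 Hardness of approximation of machine minimization

This section contains the proofs of Theorems 1 and 2. We recall Label Cover in Section 2.1, give the construction in Section 2.2, and analyze it in Sections 2.3 and 2.4.

### 2.1 Preliminaries

Logarithms are binary, and $[k]=\{1,\dots,k\}$. The *density* of a subset of a finite set is the fraction of the elements that it contains.

A *Label Cover* instance consists of a bipartite graph with sides $X,Y$ and edge set $F$, two label sets $\Sigma,\Sigma'$, and a map $\pi_f:\Sigma\to\Sigma'$ for each $f\in F$. A *labeling* $\lambda$ maps $X$ to $\Sigma$ and $Y$ to $\Sigma'$. It *satisfies* the edge $f=(x,y)$ if $\pi_f(\lambda(x))=\lambda(y)$. The instance is *biregular* if, on each side, all vertices have the same positive degree.

We use the following standard consequence of the PCP theorem and parallel repetition. Biregularity comes from the bounded-occurrence form of 3SAT in [12].

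**Theorem 4** ([4, 12, 19]). *Given a 3SAT formula $\varphi$ with $s\ge2$ clauses and a number $\delta\in(0,1/2]$, one can construct in time $s^{O(\log(1/\delta))}$ a biregular Label Cover instance with $|F|\le s^{O(\log(1/\delta))}$ and $|\Sigma|\le(1/\delta)^{O(1)}$ such that:*

- *if $\varphi$ is satisfiable, some labeling satisfies every edge;*
- *otherwise, every labeling satisfies at most a $\delta$-fraction of the edges.*

### 2.2 The reduction from Label Cover

Fix a formula $\varphi$ and an integer $k\ge2$. Apply Theorem 4 with $\delta=1/(4k)$, and put $r=\lceil\log(8k)\rceil$. A *question* is a tuple $q\in X^r$, and an *answer* is a tuple $a\in\Sigma^r$. We write $q[b]$ and $a[b]$ for their $b$-th coordinates.

**The gadget.** The gadget has one job $(D,q)$ for every set $D\subseteq[2k]$ with $|D|<k$ and every question $q$. This job has one option $(D,q,j,a)$ for every $j\in[2k]\setminus D$ and every answer $a$. We say that this option is *in column $j$*. Options will be turned into subpaths below.

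**Tests.** A *test* $\tau$ is given by the following data:

1. a sequence $j_1,\dots,j_k$ of distinct elements of $[2k]$;
2. a coordinate $b\in[r]$, a vertex $y\in Y$, and edges $f_i=(x_i,y)\in F$ for $i\in[k]$, not necessarily distinct;
3. questions $q_1,\dots,q_k$ with $q_i[b]=x_i$, and answers $a_1,\dots,a_k$;
4. a set $I\subseteq[k]$.

For $i\in[k]$, define
$$D_i=\{j_1,\dots,j_{i-1}\},\qquad o_i=(D_i,q_i,j_i,a_i),\qquad z_i=\pi_{f_i}(a_i[b]).$$
Thus $o_i$ is an option of the gadget, and $z_i$ is the label that it implies for $y$. We call $o_i$ a *member* of $\tau$ if $i\in I$ and $z_i\ne z_{i'}$ for all $i'\in I$ with $i'<i$. The members of a test lie in distinct columns and imply distinct labels for $y$. Let $t$ be the number of tests.

**The tree of gadgets.** For $0\le h\le k$, a *node of level $h$* is a sequence of $h$ tests. The empty sequence is the root. A node $\nu$ of level $h<k$ has a child $\nu\tau$ for every test $\tau$.

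Each node of level $h<k$ receives its own copy of the gadget. We say that these jobs and options have level $h$, and we give each of these jobs weight $t^{k-1-h}$. The levels $0,\dots,k-1$ then have equal total weight. Nodes of level $k$ have no jobs. Number all jobs from $1$ to $N$.

**The layout.** By symmetry, the gadget has the same number of options in each column. Denote this number by $S-1$, and set
$$\ell_k=1,\qquad \ell_h=S\,(t\,\ell_{h+1}+N+1)\quad\text{for }0\le h<k.$$
Every node of level $h$ will own $2k$ disjoint subpaths with $\ell_h$ edges each, its *columns*. The path $G$ has $2k\ell_0$ edges and is divided into the columns of the root.

Suppose that the columns of a node $\nu$ of level $h<k$ are defined. For each $j\in[2k]$, we proceed as follows.

- **(A)** Divide column $j$ of $\nu$ into $S$ *slots* of equal length. Assign one slot to each option of $\nu$ in column $j$. The remaining slot is the *spare* slot.
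- **(B)** Divide each slot, from left to right, into $t$ *cells* of $\ell_{h+1}$ edges and then $N+1$ *padding* edges. The cells are indexed by the tests.
- **(C)** An option of job number $i$ is the subpath formed by all cells of its slot and the first $i$ padding edges.
- **(D)** If a test $\tau$ has a member in column $j$, then column $j$ of $\nu\tau$ is cell $\tau$ in the slot of that member. Otherwise, it is cell $\tau$ in the spare slot.

The padding matters only in Section 3. We denote the resulting instance by $\mathcal I(\varphi,k)$. The next lemma records its structure.

**Lemma 5.** *The instance $\mathcal I(\varphi,k)$ has size $s^{O(k^2\log^2k)}$, even with all numbers written in unary, and it can be built within the same time bound. Moreover:*

1. *Distinct options of the same level are disjoint.*
2. *Let $\nu=(\tau_1,\dots,\tau_h)$ and $g<h$. An option of level $g$ meets column $j$ of $\nu$ if and only if it belongs to the node $(\tau_1,\dots,\tau_g)$ and is the member of $\tau_{g+1}$ in column $j$. In that case it contains the column.*
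3. *Any two options are nested, or are disjoint with at least one edge between them.*
4. *Two options have the same length if and only if they belong to the same job.*

*Proof.* We have $|X|,|Y|\le|F|\le s^{O(\log k)}$, $|\Sigma|\le k^{O(1)}$ and $r=O(\log k)$. Hence
$$t\le(2k)^k\cdot r\cdot|F|^k\cdot(|X||\Sigma|)^{rk}\cdot2^k\le s^{O(k\log^2k)}.$$
Also, $S\le1+4^k(|X||\Sigma|)^r$ and $N\le k\,t^k4^k|X|^r$. Downward induction gives $\ell_h\le(N+1)(2St)^{k-h}$. These estimates imply the bounds on size and time.

By induction on $h$, all columns of all nodes of level $h$ are pairwise disjoint. The same then holds for all slots of one level, which proves (1).

Column $j$ of $\nu$ lies inside column $j$ of $(\tau_1,\dots,\tau_{g+1})$. The latter is a cell of the level-$g$ slot specified in (D). This proves (2), and it shows that intersecting options are nested.

Consider the edge immediately to the right of an option $o$. It is a padding edge of the slot of $o$, so it lies in no option of the same or a larger level. By (2), an option of a smaller level that contains this edge also contains $o$. This proves (3).

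An option of job number $i$ at level $h$ has length $t\ell_{h+1}+i$. This number lies strictly between $\ell_{h+1}$ and $\ell_h$, so it determines $h$ and then $i$. This proves (4). ∎

The following two lemmas establish the gap.

**Lemma 6.** *If $\varphi$ is satisfiable, then $\mathcal I(\varphi,k)$ has a complete schedule of load $1$.*

**Lemma 7.** *There is a number $\varepsilon_k\ge2^{-O(k^2\log^2k)}$, depending only on $k$, with the following property. If $\varphi$ is unsatisfiable, then every schedule of $\mathcal I(\varphi,k)$ that has at least a $(1-\varepsilon_k)$-fraction of the total weight has load at least $k/8$.*

We first deduce the two theorems.

*Proof of Theorem 1.* By Lemmas 6 and 7, an algorithm with ratio less than $k/8$ on $\mathcal I(\varphi,k)$ decides whether $\varphi$ is satisfiable. It suffices that the algorithm achieves this ratio when the optimum is $1$, since we can check its output. The options are nested or disjoint by Lemma 5.

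For the first claim, assume $\varepsilon<1/2$ and take $k=\lceil(\log s)^{1/\varepsilon}\rceil$. The instance has size $n\le2^{\mathrm{poly}(\log s)}$. Since $\log s\le k^\varepsilon$, we have $\log n=O(k^{2+\varepsilon}\log^2k)$. Therefore
$$(\log n)^{1/2-\varepsilon}=O(k^{1-\varepsilon}\log k),$$
which is less than $k/8$ for large $s$. An algorithm with this ratio would solve 3SAT in quasi-polynomial time.

For the second claim, take $k=\lceil s^{1/3}\rceil$. Then $\log n=O(k^2\log^3k)$. The function $x\mapsto\sqrt x/(\log x)^{3/2}$ is increasing for large $x$, so
$$\frac{\sqrt{\log n}}{(\log\log n)^{3/2}}=O(k).$$
An algorithm whose ratio is a sufficiently small constant times the left-hand side would solve 3SAT in time $2^{O(s^{2/3}\log^3s)}=2^{o(s)}$. By the sparsification lemma [16], this contradicts ETH. ∎

*Proof of Theorem 2.* Take $k=8c+8$ and $\varepsilon=\varepsilon_k$. For fixed $c$, the reduction runs in polynomial time. Since $k/8>c$, Lemmas 6 and 7 give the two cases. ∎

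### 2.3 Completeness

*Proof of Lemma 6.* Let $\lambda$ be a labeling that satisfies all edges. Call an option $(D,q,j,a)$ *truthful* if $a[b]=\lambda(q[b])$ for every $b\in[r]$. If a member $o_i$ of a test is truthful, then
$$z_i=\pi_{f_i}(\lambda(x_i))=\lambda(y).$$
The members of a test have distinct values $z_i$. Hence every test has at most one truthful member.

We schedule the jobs level by level, using only truthful options. Consider a node $\nu=(\tau_1,\dots,\tau_h)$ with $h<k$. Call a column of $\nu$ *blocked* if it meets a chosen option of a smaller level. By Lemma 5(2), such an option is a truthful member of one of $\tau_1,\dots,\tau_h$, and it blocks only one column of $\nu$. So at most $h\le k-1$ columns of $\nu$ are blocked.

Each job $(D,q)$ of $\nu$ has $|D|\le k-1$. Among the $2k$ columns there is therefore one that is neither blocked nor in $D$. We choose the truthful option of the job in that column.

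No chosen option meets a chosen option of a smaller level. By Lemma 5(1), it meets no other option of its own level either. The schedule is complete and has load $1$. ∎

### 2.4 Soundness

Assume from now on that $\varphi$ is unsatisfiable. We first study a single gadget. A schedule of the gadget is *half-complete* if, for every $D$, it schedules at least half of the jobs $(D,q)$ with $q\in X^r$. A test is *hit* if at least $k/4$ of its members are chosen.

**Lemma 8.** *There is a number $\gamma\in(0,1]$ with $\gamma\ge2^{-O(k\log^2k)}$, depending only on $k$, such that every half-complete schedule of the gadget hits at least a $\gamma$-fraction of the tests.*

*Proof.* We construct a random test that is hit with constant probability, and then compare its distribution with the uniform one.

*Choosing the columns.* We define $j_1,\dots,j_k$ in turn. Given $D_i=\{j_1,\dots,j_{i-1}\}$, let $j_i$ be a column in which the largest number of jobs $(D_i,q)$ is scheduled. These jobs have no options in the columns of $D_i$, so $j_1,\dots,j_k$ are distinct.

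Let $Q_i\subseteq X^r$ be the set of questions $q$ for which $(D_i,q)$ is scheduled in column $j_i$. By half-completeness, $Q_i$ has density at least $1/(4k)$. For $q\in Q_i$, let $\alpha_i(q)$ be the answer in the chosen option of $(D_i,q)$.

*Large projections.* Put $\eta=1/(8kr)$. For $i\in[k]$, $b\in[r]$ and $x\in X$, define
$$Q_{i,b}(x)=\{q\in Q_i: q[b]=x\},\qquad X_{i,b}=\{x\in X: |Q_{i,b}(x)|\ge\eta|X|^{r-1}\}.$$
Let $\rho_{i,b}$ be the density of $X_{i,b}$ in $X$.

For each $b$, the questions $q\in Q_i$ with $q[b]\notin X_{i,b}$ have density at most $\eta$ in $X^r$. After we remove these questions for all $b$, the rest of $Q_i$ lies in $X_{i,1}\times\dots\times X_{i,r}$. Thus
$$\prod_{b=1}^r\rho_{i,b}\ \ge\ \frac1{4k}-r\eta\ =\ \frac1{8k}\ \ge\ 2^{-r}.$$
The inequality of arithmetic and geometric means gives
$$\frac1r\sum_{b=1}^r\rho_{i,b}\ge\frac12\qquad\text{for every }i\in[k].\tag{1}$$

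*A random test.* We keep $j_1,\dots,j_k$ fixed and draw the remaining data as follows.

- Choose $b\in[r]$ and $y\in Y$ uniformly and independently.
- For each $i$, independently choose a uniform edge $f_i=(x_i,y)$ at $y$.
- Set $I=\{i: x_i\in X_{i,b}\}$.
- For each $i\in I$, independently choose $q_i$ uniformly from $Q_{i,b}(x_i)$, and set $a_i=\alpha_i(q_i)$.
- For each $i\notin I$, independently choose $q_i$ uniformly subject to $q_i[b]=x_i$, and let $a_i$ be some fixed answer.

For $i\in I$, the option $o_i$ is chosen by the schedule. So all members of this test are chosen. By biregularity, each $x_i$ is uniform on $X$, and it is independent of $b$. Hence (1) gives $\mathbb E|I|\ge k/2$.

*Few collisions.* Say that two distinct indices $i,i'$ *collide* if both lie in $I$ and $z_i=z_{i'}$. We claim that this has probability at most $\delta$.

Fix $i$ and $i'$, and condition on $b$. Define a random labeling $\lambda$ by treating all vertices independently:

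- For $x\in X_{i,b}$, draw $q$ uniformly from $Q_{i,b}(x)$ and set $\lambda(x)=\alpha_i(q)[b]$.
- For $y\in Y$, draw a uniform edge $f'=(x',y)$ at $y$. If $x'\in X_{i',b}$, draw $q'$ uniformly from $Q_{i',b}(x')$ and set $\lambda(y)=\pi_{f'}(\alpha_{i'}(q')[b])$.
- Fill in all other labels arbitrarily.

Now take a uniform edge $f=(x,y)$ of $F$. The edge $f$ and the draws made at $x$ and at $y$ have the same joint distribution as the corresponding draws for $i$ and $i'$ in the random test. Under this identification, a collision implies that $\lambda$ satisfies $f$. Every labeling satisfies at most a $\delta$-fraction of the edges, which proves the claim.

Let $M$ be the number of members of the random test. Every index of $I$ that does not give a member collides with an earlier index. Therefore
$$\mathbb E M\ \ge\ \frac k2-\binom k2\delta\ \ge\ \frac{3k}8.$$
As $M\le k$, we also have $\mathbb EM\le k/4+k\Pr[M\ge k/4]$. So the random test is hit with probability at least $1/8$.

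*Counting tests.* Let $\Delta$ be the degree of the vertices in $Y$. Any given test is drawn with probability at most
$$p=\Big(r\,|Y|\,\Delta^k\,\big(\eta|X|^{r-1}\big)^k\Big)^{-1}.$$
Hence at least $1/(8p)$ tests are hit. On the other hand,
$$t\le(2k)^k\cdot r\,|Y|\,\Delta^k\cdot|X|^{(r-1)k}\cdot|\Sigma|^{rk}\cdot2^k.$$
The fraction of tests that are hit is thus at least
$$\frac1{8pt}\ \ge\ \frac18\left(\frac{\eta}{4k|\Sigma|^r}\right)^k.$$
Since $|\Sigma|\le k^{O(1)}$ and $r=O(\log k)$, this is at least $2^{-O(k\log^2k)}$, with an absolute constant in the exponent. ∎

We now apply Lemma 8 along the tree.

*Proof of Lemma 7.* Set
$$\varepsilon_k=\frac{(\gamma/2)^k}{k\,4^k}\ \ge\ 2^{-O(k^2\log^2k)}.$$
Consider a schedule that omits at most an $\varepsilon_k$-fraction of the total weight. The $k$ levels with jobs have equal weight, and so do all jobs within one level. Hence the schedule omits at most a $k\varepsilon_k$-fraction of the jobs of each level.

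Call a node of level less than $k$ *deficient* if the schedule of its gadget is not half-complete. There are at most $4^k/2$ sets $D$, so a deficient node omits more than a $4^{-k}$-fraction of its jobs. In each level, the fraction of deficient nodes is therefore at most
$$k4^k\varepsilon_k=(\gamma/2)^k.$$

For a node $\nu$ of level $h$, let $L_j(\nu)$ be the number of chosen options of level less than $h$ that contain column $j$ of $\nu$. Put $L(\nu)=\sum_{j=1}^{2k}L_j(\nu)$. By Lemma 5(2),
$$L(\nu\tau)=L(\nu)+\big|\{\text{members of }\tau\text{ chosen in the gadget of }\nu\}\big|.\tag{2}$$

Call a node of level $h$ *heavy* if $L(\nu)\ge hk/4$, and let $\beta_h$ be the fraction of heavy nodes in level $h$. We show by induction that $\beta_h\ge(\gamma/2)^h$.

The root is heavy. Let $h<k$, and consider a heavy node of level $h$ that is not deficient. By Lemma 8 and (2), at least a $\gamma$-fraction of its children are heavy. All nodes of level $h$ have $t$ children, so
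$$\beta_{h+1}\ \ge\ \gamma\Big(\beta_h-(\gamma/2)^k\Big)\ \ge\ \gamma\cdot\tfrac12(\gamma/2)^h\ =\ (\gamma/2)^{h+1}.$$

In particular, some node $\nu$ of level $k$ is heavy, that is, $L(\nu)\ge k^2/4$. One of its $2k$ columns is then contained in at least $k/8$ chosen options. ∎

## 3 Hardness of spanUFP with several rounds

We finish by turning $\mathcal I(\varphi,k)$ into an instance of spanUFP. The capacities will confine each task to the options of its job.

Keep the path $G$, and let $m$ be its number of edges. By Lemma 5(4), all options of job $i$ have a common length $p(i)$. Create a task $i$ with this length, the weight of the job, the time window $E$, and the demand
$$d(i)=3m-p(i).$$
For each edge $e$, set
$$u(e)=\max\{d(i):\text{some option of job }i\text{ contains }e\},$$
where $u(e)=0$ if no option contains $e$.

**Lemma 9.** *The feasible solutions of this spanUFP instance are exactly the schedules of $\mathcal I(\varphi,k)$ of load at most $1$.*

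*Proof.* Task $i$ fits on each option of job $i$, by the definition of $u$. So every schedule of load at most $1$ is feasible.

Conversely, all demands are at least $2m$ and all capacities are less than $3m$. No two tasks of a feasible solution can therefore share an edge. It remains to show that if task $i$ is placed on a subpath $P$, then $P$ is an option of job $i$.

The edges of capacity at least $d(i)$ are exactly those that lie in some option of length at most $p(i)$. By Lemma 5(3), each maximal run of such edges is a single option of length at most $p(i)$. Hence $P$ is contained in one of these options. As $P$ has $p(i)$ edges, it equals that option. By Lemma 5(4), the option belongs to job $i$. ∎

*Proof of Theorem 3.* A family of subpaths can be partitioned into $c$ families of pairwise disjoint subpaths if and only if no edge lies in more than $c$ of them. By Lemma 9, a set of tasks can therefore be scheduled in $c$ rounds if and only if the corresponding jobs have a schedule of load at most $c$.

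Thus Lemmas 6 and 7 hold for the spanUFP instance, with the number of rounds in place of the load. By Lemma 5, this instance has size $s^{O(k^2\log^2k)}$. Its demands and capacities are less than $3m$, and its weights are at most $t^{k-1}\le m$. The proofs of Theorems 1 and 2 now apply with the same choices of $k$. ∎
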